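\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\claim}[1]{\medskip\noindent\textbf{#1.} Claim: }
\newcommand{\poc}{\smallskip\noindent\textit{Proof of claim.} }

\begin{document}

\title{Hamiltonian ODE's Without Deficiency:\\ The Plasma in the Mass--Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a measure evolving under a Hamiltonian ODE can send mass to infinity in finite time through its own Coulomb interaction. In four space dimensions, where the Vlasov--Poisson system is mass critical, this is known to happen for attractive forces. We prove that repulsive forces produce no such deficiency. Every bounded integrable density, of any size and with \emph{no condition on its energy or its moments}, launches a global solution which keeps all of its mass, is carried by a global flow, and scatters. The principal estimate is tightness in momentum for all time, with a constant that is polynomial in the scale--invariant quantity $\|f\|_{L^1}\|f\|_{L^\infty}$.
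\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The evolution of a measure on phase space along the symplectic gradient of a functional was set up in \cite{AG}. Chayes, Gangbo and Lei \cite{CGL} carried the theory over to dynamics in which particles reach infinity in finite time, so that the measure becomes \emph{deficient}. Their interaction is smooth, and any deficiency is the work of an external potential. Their passage to the limit rests on tightness in the momentum variable, which they derive from a hypothesis of no return. When the interaction is that of Coulomb, the Hamiltonian ODE is the Vlasov--Poisson system, and tightness in momentum becomes the central difficulty: the measure may now accelerate \emph{itself} to infinity.

Ambrosio, Colombo and Figalli \cite{ACF} have shown what is at stake. For any integrable datum they obtain a generalized solution, but its field is produced by an effective density $\rho^{\rm eff}\ge\rho$ which also counts mass at infinite velocity. For repulsive forces and \emph{finite energy} they prove that $\rho^{\rm eff}=\rho$ and, in dimension $d\le4$, that almost no trajectory blows up. For $d=3$, smooth compactly supported data give global solutions for either sign of the force \cite{LP,Pf}. For $d=4$ the attractive system blows up \cite{H}, and it can lose all of its mass at once (see \cite{LMR} and Remark \ref{rem:sharp}). Global well--posedness of the repulsive system for $d=4$ is a recent theorem of Katriadakis \cite{K}, and scattering under a decay assumption on the field was obtained in \cite{Pa}. To our knowledge, all large data results in this dimension rely on finite energy. The natural space is larger: for $d=4$ the scaling of the equation preserves every Lebesgue norm of the density $f$, so $L^1\cap L^\infty$ is a \emph{critical} space. In it nothing is gained by shortening the time interval, and an arbitrarily small amount of mass may hold an unlimited supply of energy with which to drive the rest.

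Here we settle the question of deficiency for the repulsive system in this critical space. The principal result, Theorem \ref{thm:tight}, concerns the characteristics $(X,V)$ of an arbitrary classical solution. It states that
\[
\iint \sup_{t\in\R} w\big(|V(t)|\big)\,f_0\,dx\,dv\ \le\ C\big(1+\|f_0\|_{L^1}\|f_0\|_{L^\infty}\big)^{C}\iint w(|v|)\,f_0\,dx\,dv
\]
for every continuous nondecreasing $w\ge0$ with $w(2r)\le 8w(r)$, where $C$ is an absolute constant. Since $w$ may be bounded, the estimate survives the passage to data with no moments at all. It follows that every nonnegative $f_0\in L^1\cap L^\infty$ launches a global solution with $\rho^{\rm eff}=\rho$, in which almost no particle goes to infinity or comes from it (Theorem \ref{thm:exist}). This solution scatters, and every bounded integrable profile occurs as an asymptotic state (Theorem \ref{thm:scatter}). Velocity moments of every order in $(0,3]$ remain bounded for all time; the propagation of moments below the energy is raised as a question, for $d=3$, in \cite[Remark 1.6]{W2}. These results are the kinetic counterpart of Dodson's global existence and scattering theorem for the defocusing mass--critical Schr\"odinger equation \cite{D}. We make no claim of uniqueness, which fails for bounded data already when $d=3$ \cite{HWX}.

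The plan of the proof is borrowed from \cite{D} and \cite{CKSTT}: a long--time estimate for the high momenta is combined with a truncated energy and a truncated interaction Morawetz inequality. In place of Strichartz estimates we use Serre's compensated integrability \cite{S1,S2}, which was applied to the kinetic tensor of the Vlasov--Poisson system by Wang \cite{W1} (see also \cite{K}). Two further ingredients close the argument. The first is a \emph{bilinear} form of Serre's inequality, which shows that particles of very different speeds interact weakly (Lemmas \ref{lem:density} and \ref{lem:inter}). The second is an inequality by which the three--body term of the Morawetz identity controls the Coulomb force (Lemma \ref{lem:three}). Together they replace the usual reduction to a minimal counterexample by a direct bootstrap, carried out in Section \ref{sec:boot}; this is why the constants are polynomial.

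\section{Preliminaries}

In this section we fix the equation and prove the estimates that need no smallness of any kind.

\subsection{The Coulomb Hamiltonian and Its Symmetries}

\begin{defn}\label{def:ham}
Let $\mathscr X$ be the set of nonnegative $f\in L^1\cap L^\infty(\R^4\times\R^4)$, and put $\m(f)=\|f\|_{L^1}\|f\|_{L^\infty}$. We write
\[
G(x)=\frac1{2|x|^2},\qquad K(x)=-\nabla G(x)=\frac{x}{|x|^4},\qquad \rho=\int f\,dv,\qquad E=K*\rho .
\]
The Hamiltonian, which is allowed to be infinite, is
\[
\mathscr H(f)=\frac12\iint|v|^2f\,dx\,dv+\frac12\int (G*\rho)\,\rho\,dx ,
\]
and its Hamiltonian ODE is the repulsive Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0 .
\end{equation}
For $f(t)\in\mathscr X$ the field is locally integrable, so Equation \eqref{VP} has a meaning in the sense of distributions. A \emph{classical solution} is a nonnegative $C^1$ solution whose support is compact over compact time intervals.
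\end{defn}

We recall from \cite{H} that each nonnegative $f_0\in C^1_c$ launches a unique maximal classical solution, which can be continued as long as the velocities in its support remain bounded. The solution is constant along the volume preserving flow $(X,V)$ of $\dot X=V$, $\dot V=E(t,X)$. By splitting the convolution at an optimal radius one has, for $\rho\ge0$,
\begin{equation}\label{sup}
\big\||K|*\rho\big\|_{L^\infty}\le C\|\rho\|_{L^1}^{1/4}\|\rho\|_{L^\infty}^{3/4},\qquad
\|G*\rho\|_{L^\infty}\le C\|\rho\|_{L^1}^{1/2}\|\rho\|_{L^\infty}^{1/2}.
\end{equation}

\begin{prop}\label{prop:sym}
Let $f$ be a classical solution and $\lambda>0$. The following are classical solutions with the same value of $\m$:
\begin{itemize}
\item[(i)] $f(-t,x,-v)$;
\item[(ii)] $\lambda^2f(\lambda t,\lambda x,v)$, whose mass is $\lambda^{-2}$ times that of $f$;
\item[(iii)] $f(\lambda^2t,\lambda x,v/\lambda)$, which has the same mass and supremum as $f$;
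\item[(iv)] the pseudo--conformal transform $\mathcal P_\lambda f$, defined for $t\ge0$ by
\[
(\mathcal P_\lambda f)\Big(\frac{t}{1+\lambda t},\ \frac{x}{1+\lambda t},\ (1+\lambda t)v-\lambda x\Big)=f(t,x,v).
\]
\end{itemize}
\end{prop}

\begin{proof}
Items (i)--(iii) are immediate. For (iv), which is well known \cite{LMR}, call the new variables $(s,y,u)$. The map $(x,v)\mapsto(y,u)$ preserves volume, and along a characteristic $dy/ds=u$ and $du/ds=(1+\lambda t)^3E(t,x)$. Since $K$ is homogeneous of degree $-3$, the last expression is the field of $\mathcal P_\lambda f$ at $(s,y)$.
\end{proof}

\subsection{Momentum Shells and \emph{a priori} Estimates}

By Proposition \ref{prop:sym}, (ii), a nonzero solution can be normalized so that
\begin{equation}\label{norm}
0\le f\le1,\qquad M:=\|f\|_{L^1}=\max\{1,\m(f)\}.
\end{equation}
In this subsection and in Section \ref{sec:boot}, $f$ is a classical solution on $[0,T]$ satisfying \eqref{norm}. The letter $C$ denotes absolute constants, and $A\lesssim B$ means $A\le CM^CB$. No constant depends on $T$.

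\begin{defn}
Let $\Sigma_0=\{|v|<1\}$ and $\Sigma_k=\{2^{k-1}\le|v|<2^k\}$ for $k\ge1$. The initial mass of the $k^{\rm th}$ shell and the normalized impulse received in it are
\[
m_k=\iint_{v\in\Sigma_k}f_0\,dx\,dv,\qquad a_k=2^{-k}\int_0^T\!\!\iint_{v\in\Sigma_k}|E|\,f\,dx\,dv\,dt .
\]
We set
\[
n_k=\sum_{j\ge0,\ |j-k|\le1}(m_j+a_j).
\]
We also fix smooth functions $0\le\chi_k(v)\le1$, equal to $1$ on $\Sigma_k$, supported in $\Sigma_k$ and its neighboring shells, with $|\nabla\chi_k|\le C2^{-k}$. Finally,
\[
\rho_k=\int\chi_kf\,dv,\qquad I_{jk}=\int_0^T\!\!\iint\frac{\rho_j(t,x)\,\rho_k(t,y)}{|x-y|^3}\,dx\,dy\,dt .
\]
\end{defn}

Only finitely many of these quantities are nonzero. Since $\rho\le\sum_j\rho_j$,
\begin{equation}\label{ak}
a_k\le2^{-k}\sum_{j\ge0}I_{jk}.
\end{equation}
For $\psi\in C^1(\R^4)$, Equation \eqref{VP} gives the balance law
\begin{equation}\label{balance}
\partial_t\int\psi f\,dv+\nabla_x\cdot\int v\,\psi f\,dv=\int E\cdot\nabla\psi\,f\,dv .
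\end{equation}
The choice $\psi=\chi_k$ yields the second of the following bounds; the other two are immediate:
\begin{equation}\label{basic}
\rho_k\le C2^{4k},\qquad \sup_{t\le T}\|\rho_k(t)\|_{L^1}\le Cn_k,\qquad \int_0^T\!\!\iint_{v\in\supp\chi_k}|E|f\le C2^kn_k .
\end{equation}

We shall use Serre's theorem \cite{S1,S2}: \emph{if $S$ is a compactly supported integrable field of symmetric positive semidefinite $5\times5$ matrices on $\R^{1+4}$ whose row--wise divergence is a finite measure, then $\int(\det S)^{1/4}\le C\|\operatorname{Div}S\|^{5/4}$.} Suppose that the divergence of the time row has total variation at most $\mu_0>0$, and that of the other rows at most $\mu_1>0$. Applying the theorem to $D\,S(D^{-1}\cdot)\,D$ with $D=\operatorname{diag}(\mu_1/\mu_0,1,1,1,1)$, we obtain
\begin{equation}\label{serre}
\iint(\det S)^{1/4}\,dx\,dt\le C\mu_0^{1/4}\mu_1 .
\end{equation}

\begin{lemma}\label{lem:density}
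For every $k\ge0$,
\begin{equation}\label{linear}
\int_0^T\!\!\int\rho_k^{7/4}\,dx\,dt\le C\,2^kn_k^{5/4}.
\end{equation}
If $k\ge j+4$, then for every $h\in\R^4$,
\begin{equation}\label{bilinear}
\int_0^T\!\!\int\rho_j(t,x)^{3/2}\rho_k(t,x+h)^{1/4}\,dx\,dt\le C\,2^j\,2^{-(k-j)/4}\,n_j\,n_k^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{basic} we may assume that $n_j,n_k>0$. Let
\[
S_k(t,x)=\mathbf 1_{[0,T]}(t)\int(1,v)\otimes(1,v)\,\chi_kf\,dv .
\]
We use \eqref{balance} with $\psi=\chi_k$ and $\psi=v_i\chi_k$, and \eqref{basic} for the force terms and the jumps at $t=0,T$. This shows that for $S_k$ we may take $\mu_0=Cn_k$ and $\mu_1=C2^kn_k$.

\claim{1} $\det S_k\ge\rho_k^7/C$.

\poc At a point where $\rho_k>0$, let $\bar v$ and $Q$ be the mean and the covariance matrix of the probability measure $\rho_k^{-1}\chi_kf\,dv$. Then $Q$ is invertible, and
\begin{equation}\label{schur}
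\det S_k=\rho_k^5\det Q,\qquad (1,v)\cdot S_k^{-1}(1,v)=\rho_k^{-1}\big(1+(v-\bar v)\cdot Q^{-1}(v-\bar v)\big).
\end{equation}
By Markov's inequality the ellipsoid $\{(v-\bar v)\cdot Q^{-1}(v-\bar v)\le8\}$ has probability at least $1/2$. Its volume is $C\sqrt{\det Q}$ and $f\le1$, so $\rho_k\le C\sqrt{\det Q}$. The claim follows.

\medskip
Claim 1 and \eqref{serre} give \eqref{linear}. Now let $k\ge j+4$, and write $S_k^h$, $\rho_k^h$ for the translates by $h$.

\claim{2} For $\lambda>0$ we have $\det(S_j+\lambda S_k^h)\ge\lambda\,4^{k-j}\rho_j^6\,\rho_k^h/C$.

\poc We may suppose that $\rho_j>0$. For symmetric matrices $A>0$ and $B\ge0$,
\[
\det(A+B)=\det A\,\det(I+A^{-1/2}BA^{-1/2})\ge\det A\ \operatorname{tr}(A^{-1}B).
\]
The mean and covariance attached to $S_j$ satisfy $|\bar v|\le2^{j+1}$ and $Q\le4^{j+1}I$, and $|v-\bar v|\ge2^{k-3}$ on $\supp\chi_k$. Hence the second identity in \eqref{schur} gives
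\[
\operatorname{tr}(S_j^{-1}S_k^h)\ge 4^{k-j}\rho_k^h/(C\rho_j),
\]
and we conclude by Claim 1.

\medskip
Choose $\lambda=2^{j-k}n_j/n_k$. For $S_j+\lambda S_k^h$ we may then take $\mu_0=Cn_j$ and $\mu_1=C2^jn_j$. By Claim 2 and \eqref{serre}, the left side of \eqref{bilinear} is at most $C(\lambda4^{k-j})^{-1/4}2^jn_j^{5/4}$, which is the right side.
\end{proof}

The next lemma bounds the interaction of two shells. The point of its second part is that the bound \emph{decreases} as the faster shell becomes faster. The pair multiplier in the proof is a variant of the one used in \cite{GJP,W2}.

\begin{lemma}\label{lem:inter}
For all $j,k\ge0$,
\begin{equation}\label{I1}
I_{jk}\le C\,2^{(j+k)/2}(n_jn_k)^{3/4}.
\end{equation}
If $k\ge j+4$, then
\begin{equation}\label{I2}
I_{jk}\le C\,2^j\,2^{-(k-j)/12}\,n_j^{2/3}n_k^{5/6}.
\end{equation}
\end{lemma}

\begin{proof}
H\"older's inequality gives $\|\rho_k\|_{L^{8/5}}^2\le\|\rho_k\|_{L^1}^{1/4}\int\rho_k^{7/4}dx$. By \eqref{basic} and \eqref{linear},
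\[
\int_0^T\|\rho_k\|_{L^{8/5}}^2\,dt\le C2^kn_k^{3/2}.
\]
The Hardy--Littlewood--Sobolev inequality bounds the integrand of $I_{jk}$ at a fixed time by $C\|\rho_j\|_{L^{8/5}}\|\rho_k\|_{L^{8/5}}$. This proves \eqref{I1}.

Now let $k\ge j+4$ and $r>0$. We split $I_{jk}$ according to whether $|x-y|\le r$.

\claim{1} The part with $|x-y|\le r$ is at most $Cr\,4^j\,2^{3(k-j)/8}\,n_j^{1/2}n_k^{3/4}$.

\poc For each $h$ we have, by \eqref{basic},
\[
\rho_j\,\rho_k^h\le C2^j\rho_j^{3/4}\rho_k^h=C2^j\Big(\rho_j^{3/2}(\rho_k^h)^{1/4}\Big)^{1/2}\Big((\rho_k^h)^{7/4}\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality and Lemma \ref{lem:density} give
\[
\int_0^T\!\!\int\rho_j\rho_k^h\,dx\,dt\le C\,4^j\,2^{3(k-j)/8}\,n_j^{1/2}n_k^{3/4}.
\]
It remains to use $\int_{|h|\le r}|h|^{-3}dh=Cr$.

\claim{2} The part with $|x-y|>r$ is at most $Cr^{-2}\,2^{-k}\,n_jn_k$.

\poc For $z,u\in\R^4$ with $u\ne0$, let
\[
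\alpha(z,u)=\frac{z\cdot u}{(r+|z|)\,|u|}.
\]
This is a $C^1$ function, and
\[
|\alpha|\le1,\qquad|\nabla_u\alpha|\le\frac C{|u|},\qquad u\cdot\nabla_z\alpha\ge\frac{r\,|u|}{(r+|z|)^2}.
\]
Put $\varphi=\chi_j(v)\chi_k(v')\,\alpha(x'-x,v'-v)$; on its support $|v'-v|\ge2^{k-3}$. With $f'=f(t,x',v')$ and integration over all four variables,
\[
\frac{d}{dt}\int\varphi\,ff'=\int\Big[\chi_j(v)\chi_k(v')\,(v'-v)\cdot\nabla_z\alpha+E(t,x)\cdot\nabla_v\varphi+E(t,x')\cdot\nabla_{v'}\varphi\Big]ff' .
\]
We have
\[
|\nabla_v\varphi|\le C2^{-j}\mathbf 1_{\supp\chi_j}(v)\chi_k(v'),\qquad |\nabla_{v'}\varphi|\le C2^{-k}\chi_j(v)\mathbf 1_{\supp\chi_k}(v').
\]
So by \eqref{basic}, the quantity $\int\varphi ff'$ and the time integrals of the two force terms are all bounded by $Cn_jn_k$. Therefore
\[
2^k\int_0^T\!\!\iint\frac{r\,\rho_j(t,x)\rho_k(t,y)}{(r+|x-y|)^2}\,dx\,dy\,dt\le Cn_jn_k .
\]
The claim follows since $|z|^{-3}\le4r^{-1}(r+|z|)^{-2}$ for $|z|>r$.

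\medskip
We have shown that $I_{jk}\le rA+r^{-2}B$, with $A$ and $B$ given by the two claims. The best choice of $r$ gives $I_{jk}\le CA^{2/3}B^{1/3}$, which is \eqref{I2}.
\end{proof}

The last preliminary estimate involves no dynamics. We write $\omega(z)=z/|z|$ and
\[
\mathcal T(\rho)=\iiint\frac{\rho(x)\rho(y)\rho(z)}{\operatorname{diam}\{x,y,z\}^3}\,dx\,dy\,dz .
\]

\begin{lemma}\label{lem:three}
Let $\rho\ge0$ be bounded and compactly supported in $\R^4$. Then
\begin{itemize}
\item[(i)] $\displaystyle\iint\omega(x-z)\cdot(K*\rho)(x)\,\rho(x)\rho(z)\,dx\,dz\ge\frac1{12}\mathcal T(\rho)$;
\item[(ii)] for every $\e>0$,
\[
\iint\frac{\rho(x)\rho(y)}{|x-y|^3}\,dx\,dy\le C\e^{1/4}\int\rho^{7/4}dx+\frac C\e\,\mathcal T(\rho).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) After symmetrization in $x$ and $y$, the left side is $\frac12\iiint\kappa\,\rho(x)\rho(y)\rho(z)$, where
\[
\kappa=\frac{(x-y)\cdot(\omega(x-z)-\omega(y-z))}{|x-y|^4}=\frac{(|x-z|+|y-z|)(1-\cos\theta)}{|x-y|^4}\ge0
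\]
and $\theta$ is the angle at $z$ of the triangle $xyz$. When $xy$ is the longest side, $\theta\ge\pi/3$, and so $\kappa\ge\frac12|x-y|^{-3}$. By symmetry these triangles account for one third of $\mathcal T(\rho)$.

(ii) Let $b(x,r)$ be the mass of $\rho$ in the ball of center $x$ and radius $r$. Then
\[
\int\frac{\rho(y)}{|x-y|^3}\,dy=3\int_0^\infty b(x,r)\,\frac{dr}{r^4},\qquad b\le\min\{b,\e\}+\frac{b^2}\e .
\]
As in \cite{Hed}, we use $b(x,r)\le Cr^4\rho^*(x)$, where $\rho^*$ is the maximal function of $\rho$, to obtain
\[
\int_0^\infty\min\{b,\e\}\,\frac{dr}{r^4}\le C\e^{1/4}\rho^*(x)^{3/4}.
\]
Moreover $\int\rho\,(\rho^*)^{3/4}\le C\int\rho^{7/4}$ by the maximal theorem. For the remaining term,
\[
3\int_0^\infty b(x,r)^2\,\frac{dr}{r^4}=\iint\frac{\rho(y)\rho(z)}{\max\{|x-y|,|x-z|\}^3}\,dy\,dz ,
\]
and this maximum is at least half of $\operatorname{diam}\{x,y,z\}$.
\end{proof}

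\section{Bootstrap Hypothesis}\label{sec:boot}

We now suppose that nearly all of the mass starts out very slowly, and that no shell has yet received much impulse. Nothing is assumed about how fast the remaining mass moves. Our aim is to show that the bound on the impulse improves itself.

\begin{hyp}\label{hyp}
For a number $\eta\in(0,1)$ and a positive integer $L$,
\[
\iint_{|v|>2^{-L}}f_0\,dx\,dv\le8^{-L}\le\eta\qquad\text{and}\qquad a_k\le\eta\quad\text{for all }k\ge0 .
\]
\end{hyp}

In what follows the constants implicit in $\lesssim$ do not depend on $L$. We begin with the high momenta.

\begin{lemma}\label{lem:tail}
There is an $\eta=\eta(M)$, with $\eta^{-1}\lesssim1$, such that under Hypothesis \ref{hyp}
\[
\sum_kw_kn_k\lesssim w_0+\sum_kw_km_k
\]
for every positive sequence with $w_k\le w_{k+1}\le8w_k$.
\end{lemma}

\begin{proof}
The hypothesis gives $n_0,n_1\le4M$ and $n_k\le4\eta$ for $k\ge2$. We use \eqref{I1} for $|j-k|\le3$ and \eqref{I2} otherwise. Since every $n_k$ is at most $4M$, this gives
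\begin{equation}\label{I3}
I_{jk}\lesssim2^{\min\{j,k\}}\,2^{-|k-j|/12}\,(n_jn_k)^{2/3}.
\end{equation}
We insert \eqref{I3} into \eqref{ak} and note that $w_k^{1/3}\,2^{\min\{j,k\}-k}\le w_j^{1/3}$. The result is
\[
w_ka_k\lesssim\sum_j2^{-|k-j|/12}\,(w_kn_k)^{2/3}\,(w_jn_j^2)^{1/3}.
\]
Let $N=\sum_kw_kn_k$, which is finite. Then $\sum_jw_jn_j^2\lesssim w_0+\eta N$. By H\"older's inequality in the pair $(j,k)$,
\[
\sum_kw_ka_k\lesssim N^{2/3}(w_0+\eta N)^{1/3}.
\]
Neighboring weights are comparable, so $N\le C\sum_kw_k(m_k+a_k)$ and
\[
N\lesssim\sum_kw_km_k+N^{2/3}w_0^{1/3}+\eta^{1/3}N .
\]
The last term is absorbed when $\eta$ is a sufficiently small multiple of a negative power of $M$. The middle term is absorbed by Young's inequality.
\end{proof}

From now on $\eta$ is fixed by Lemma \ref{lem:tail}. The sign of the interaction, unused so far in the dynamics, enters the next statement twice.

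\begin{prop}\label{prop:improve}
There is an $L=L(M)$, with $8^{-L}\le\eta$ and $2^L\lesssim1$, such that Hypothesis \ref{hyp} implies $a_k\le\eta/2$ for all $k\ge0$.
\end{prop}

\begin{proof}
We work with a general $L$ and choose it at the end. Lemma \ref{lem:tail} with $w_k=8^{\min\{k,L\}}$, for which $\sum_kw_km_k\le M+1$, gives
\begin{equation}\label{decay}
n_k\lesssim8^{-\min\{k,L\}} .
\end{equation}
Let $0\le\chi(v)\le1$ be smooth, equal to $1$ for $|v|\le2^L$ and supported in $\{|v|<2^{L+1}\}$, with $|\nabla\chi|\le C2^{-L}$. We set
\[
g=\chi f,\qquad\rho_g=\int g\,dv,\qquad E_g=K*\rho_g,\qquad E'=E-E_g .
\]
The slow part $g$ solves
\begin{equation}\label{geq}
\partial_tg+v\cdot\nabla_xg+(E_g+E')\cdot\nabla_vg=\sigma,\qquad\sigma:=f\,E\cdot\nabla\chi .
\end{equation}

\claim{1} The perturbations in \eqref{geq} satisfy
\[
\int_0^T\!\!\iint|\sigma|\lesssim8^{-L},\qquad\int_0^T\!\!\iint(1+|v|)\,|E'|\,g\lesssim4^{-L}.
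\]

\poc Since $\nabla\chi$ vanishes outside $\Sigma_{L+1}$, the first integral is at most $Ca_{L+1}$, and \eqref{decay} applies. Next, $g\le\sum_{j\le L+1}\chi_jf$ and $\rho-\rho_g\le\sum_{k\ge L+1}\rho_k$. By \eqref{I3} and \eqref{decay}, the second integral is at most
\[
C\sum_{j\le L+1\le k}2^jI_{jk}\lesssim\sum_{j\le L+1\le k}4^j\,2^{-(k-j)/12}\,(8^{-j}8^{-L})^{2/3}\lesssim4^{-L}.
\]

\claim{2} For all $t\le T$ we have $\iint|v|\,g(t)\lesssim2^{-L/2}$.

\poc We first bound the initial energy of $g$. By Hypothesis \ref{hyp},
\[
\iint|v|^2g(0)\le M4^{-L}+4^{L+1}8^{-L}\lesssim2^{-L}.
\]
Write $\rho_g(0)=\rho'+\rho''$, where $\rho'$ comes from $|v|\le2^{-L}$. Then $\rho'\le C2^{-4L}$, $\rho''\le C2^{4L}$ and $\|\rho''\|_{L^1}\le8^{-L}$. By \eqref{sup},
\[
\int(G*\rho_g)\rho_g\,\Big|_{t=0}\le2M\|G*\rho'\|_{L^\infty}+8^{-L}\|G*\rho''\|_{L^\infty}\lesssim2^{-L}.
\]
Thus $\mathscr H(g(0))\lesssim2^{-L}$. From \eqref{geq},
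\[
\frac d{dt}\mathscr H(g)=\iint v\cdot E'\,g+\iint\Big(\frac{|v|^2}2+G*\rho_g\Big)\sigma .
\]
On the support of $\sigma$ the bracket is $\lesssim4^L$, again by \eqref{sup}. Claim 1 therefore gives $\mathscr H(g(t))\lesssim2^{-L}$ for all $t\le T$. The potential energy is nonnegative, so the same bound holds for the kinetic energy. We conclude by the Cauchy--Schwarz inequality.

\claim{3} We have $\int_0^T\mathcal T(\rho_g)\,dt\lesssim2^{-L/2}$.

\poc With $g'=g(t,x',v')$, consider the interaction Morawetz functional
\[
\mathcal I(t)=\int\omega(x-x')\cdot(v-v')\,gg'\,dx\,dv\,dx'\,dv' .
\]
By Claim 2, $|\mathcal I|\lesssim2^{-L/2}$. The matrix $\nabla\omega$ is locally integrable and $g$ is $C^1$ with compact support, so we may differentiate and integrate by parts:
\begin{align*}
\mathcal I'(t)={}&\int(v-v')\cdot\nabla\omega(x-x')\,(v-v')\,gg'
+2\iint\omega(x-x')\cdot E_g(x)\,\rho_g(x)\rho_g(x')\\
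&+2\iint\omega(x-x')\cdot E'(x)\,\rho_g(x)\rho_g(x')
+2\int\omega(x-x')\cdot(v-v')\,\sigma g' .
\end{align*}
The first term is nonnegative, since $\nabla\omega$ is the Hessian of $|x|$. The second is at least $\mathcal T(\rho_g)/6$ by Lemma \ref{lem:three}, (i). By Claim 1, the time integrals of the third and fourth terms are $\lesssim4^{-L}$ in absolute value; for the fourth we use $|v-v'|\le2^{L+2}$. Integration in time proves the claim.

\claim{4} We have $\int_0^T\!\int\rho_g|E|\,dx\,dt\lesssim2^{-L/10}$.

\poc By \eqref{linear} and \eqref{decay},
\[
\|\rho_g\|_{L^{7/4}([0,T]\times\R^4)}\le C\sum_{k\le L+1}\big(2^kn_k^{5/4}\big)^{4/7}\lesssim1 .
\]
Lemma \ref{lem:three}, (ii), and Claim 3 then give
\[
\int_0^T\!\!\int\rho_g|E_g|\,dx\,dt\lesssim\e^{1/4}+\e^{-1}2^{-L/2}.
\]
We take $\e=2^{-2L/5}$ and add the bound on $E'$ from Claim 1.

\medskip
Since $g=f$ on $\Sigma_k$ for $k\le L$, Claim 4 gives $a_k\lesssim2^{-L/10}$ for these $k$. For $k>L$ we have $a_k\le n_k\lesssim8^{-L}$. It suffices to take for $2^L$ a large multiple of a large power of $M$.
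\end{proof}

\section{Consequences of the Bootstrap}

\subsection{Tightness in Momentum}

\begin{defn}
A \emph{weight} is a continuous nondecreasing function $w:[0,\infty)\to[0,\infty)$ with $w(2r)\le8w(r)$ for all $r$. Examples are $r^p$ with $0<p\le3$, and $\min\{1,r/R\}$ with $R>0$. Dilations and truncations of weights are weights.
\end{defn}

\begin{thm}[Tightness for All Time]\label{thm:tight}
There is an absolute constant $C$ with the following property. Let $f_0\in C^1_c(\R^4\times\R^4)$ be nonnegative, and put $\Gamma=C(1+\m(f_0))^C$. Then the classical solution with datum $f_0$ is global, and:
\begin{itemize}
\item[(i)] for every weight $w$,
\[
\iint\sup_{t\in\R}w\big(|V(t)|\big)\,f_0\,dx\,dv\le\Gamma\iint w(|v|)\,f_0\,dx\,dv ;
\]
\item[(ii)] for every weight $w$,
\[
\iint\sup_{t\in\R}w\big(|X(t)-tV(t)|\big)\,f_0\,dx\,dv\le\Gamma\iint w(|x|)\,f_0\,dx\,dv ;
\]
\item[(iii)] if $R>0$ is such that $\iint_{|v|>R}f_0\le\|f_0\|_{L^1}/\Gamma$, then
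\[
\int_\R\iint\frac{|E|\,f}{R+|v|}\,dx\,dv\,dt\le\Gamma\|f_0\|_{L^1}.
\]
\end{itemize}
\end{thm}

\begin{proof}
By time reversal it is enough to consider $t\ge0$, and we may assume that $f_0\ne0$. The statement is invariant under the scalings of Proposition \ref{prop:sym}, so we impose \eqref{norm}. Let $\eta$ and $L$ be given by Lemma \ref{lem:tail} and Proposition \ref{prop:improve}. Let $R_0$ be the smallest radius outside of which, in velocity, $f_0$ has mass at most $8^{-L}$. As $M\ge1$, we have $R_0>0$, and this mass equals $8^{-L}$. By Proposition \ref{prop:sym}, (iii), we may assume that $R_0=2^{-L}$.

Let $[0,T^*)$ be the maximal interval of existence. The function $T\mapsto\sup_ka_k$ is continuous on it and vanishes at $T=0$. By Proposition \ref{prop:improve} it takes no value in $(\eta/2,\eta]$. Thus Hypothesis \ref{hyp} holds for every $T<T^*$, and so does the conclusion of Lemma \ref{lem:tail}.

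\claim{1} $T^*=\infty$.

\poc This part of the statement is due to Katriadakis \cite{K}; we include a short derivation. Suppose that $T^*<\infty$. Within this claim, constants may depend on $f_0$, $T^*$ and the exponent $s$ below, but not on $T<T^*$. Lemma \ref{lem:tail} with $w_k=8^k$ gives $n_k\le C2^{-sk}$ with $s=3$. We show that any such exponent $s\ge3$ can be raised by $4/3$.

Let $\theta>0$. By \eqref{sup} and \eqref{basic}, $I_{jk}\le C2^{3j}n_k$. So for $J=J(\theta)$ large, the terms of \eqref{ak} with $j<k/3-J$ contribute at most $\theta n_k$. By \eqref{I1} and Young's inequality, the others contribute at most
\[
C_\theta\,2^{-k/2}\,2^{(1/2-3s/4)k/3}\,n_k^{3/4}\le\theta n_k+C_\theta2^{-(s+4/3)k}.
\]
Since $m_k=0$ for large $k$, the finite quantity $Z=\sup_k2^{(s+4/3)k}n_k$ satisfies $Z\le C_\theta+C\theta Z$. Choosing $\theta$ small bounds $Z$, as desired.

After seven such steps $s>12$. Then $\|E\|_{L^\infty}\le C\sum_k2^{3k}n_k^{1/4}\le C$ on $[0,T^*)$, by \eqref{sup} and \eqref{basic}. The velocities remain bounded, which contradicts the maximality of $T^*$.

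\claim{2} Item (i) holds.

\poc Let $w\not\equiv0$, and put $w_k=w(2^k)>0$ and $W=\iint w(|v|)f_0$. The choice of $R_0$ gives $8^{-L}w(2^{-L})\le W$. Hence
\[
w_0\le8^Lw(2^{-L})\le64^LW\lesssim W .
\]
Also $\sum_kw_km_k\le Mw_0+8W$. So Lemma \ref{lem:tail} gives $\sum_kw_ka_k\lesssim W$.

Let $V^*=\max_{t\le T}|V(t)|$. If $V^*<2$, then $w(V^*)\le8w_0$. Otherwise $2^{k-1}\le V^*<2^k$ for some $k\ge2$, and there are two cases. If the initial speed satisfies $|v|\ge2^{k-2}$, then $w(V^*)\le64w(|v|)$. If $|v|<2^{k-2}$, the particle crosses the whole shell $\Sigma_{k-1}$, where it receives an impulse of at least $2^{k-2}$; the mass of such particles is at most $2a_{k-1}$. Altogether,
\[
\iint w(V^*)f_0\le8Mw_0+64W+2\sum_{k\ge2}w_ka_{k-1}\lesssim W .
\]
We now let $T\to\infty$.

\claim{3} Items (ii) and (iii) hold.

\poc Item (i) is now known for all classical solutions. Applied to $\mathcal P_\lambda f$ with the weight $w(\cdot/\lambda)$, it gives
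\[
\iint\sup_{t\ge0}w\big(|(\lambda^{-1}+t)V(t)-X(t)|\big)f_0\lesssim\iint w\big(|\lambda^{-1}v-x|\big)f_0 .
\]
Letting $\lambda\to\infty$, with Fatou's lemma on the left, we obtain (ii).

For (iii), we may take $\Gamma\ge8^LM$. The assumption then forces $R\ge2^{-L}$, so that $(R+|v|)^{-1}\le2^{L+1-k}$ on $\Sigma_k$. The integral over $[0,T]$ is thus at most $2^{L+1}\sum_ka_k$, which is $\lesssim1$ by Lemma \ref{lem:tail} with $w_k\equiv1$.
\end{proof}

\subsection{Limiting Dynamics and Conservation of Mass}

We now pass to arbitrary data in $\mathscr X$. For the Lagrangian description of the limit we quote the following from \cite{ACF} (Theorem 2.2 of the arXiv version, together with the no blow--up criterion applied in the proof of Corollary 2.3).

\emph{Let $f$ be a nonnegative, weakly continuous distributional solution of Equation \eqref{VP} on $[0,T]$, bounded in $L^1\cap L^\infty$. Then $f$ is transported by the maximal regular flow of $(v,E)$. Suppose in addition that, with $z=(x,v)$,}
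\begin{equation}\label{acf}
\int_0^T\!\!\iint\frac{(|v|+|E|)\,f}{(1+|z|)\log(2+|z|)}\,dx\,dv\,dt<\infty .
\end{equation}
\emph{Then this incompressible flow is defined on $[0,T]$ for $f_0$--almost every initial point, $f(t)$ is the image of $f_0$ under it, and $\iint\psi(f(t))$ is constant for every Borel $\psi\ge0$ with $\psi(0)=0$.}

\begin{thm}[Global Solutions Without Deficiency]\label{thm:exist}
Let $f_0\in\mathscr X$ and $\Gamma=C(1+\m(f_0))^C$. Let $f_0^n\in C_c^1$ be any sequence with $0\le f_0^n\le\|f_0\|_{L^\infty}$ and $f_0^n\to f_0$ in $L^1$, and let $f^n$ be the corresponding classical solutions. Then, along a subsequence, $f^n(t)\to f(t)$ in $L^1$ for every $t\in\R$. The limit has the following properties:
\begin{itemize}
\item[(i)] $f\in C(\R;L^1)$, $f(0)=f_0$, and $f$ solves Equation \eqref{VP} with the field $E=K*\rho$ of its own density.
\item[(ii)] For $f_0$--almost every initial point the trajectory of $(v,E)$ exists for all time, and $f(t)$ is the image of $f_0$ under this incompressible flow. The mass and all $L^p$ norms are conserved.
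\item[(iii)] For every weight $w$ and every $t\in\R$,
\[
\iint w(|v|)\,f(t)\le\Gamma\iint w(|v|)\,f_0,\qquad\iint w(|x-tv|)\,f(t)\le\Gamma\iint w(|x|)\,f_0 .
\]
\end{itemize}
\end{thm}

\begin{proof}
We may assume that $f_0\ne0$. Theorem \ref{thm:tight} applies to each $f^n$, with constants $\Gamma_n$ satisfying $\limsup\Gamma_n\le\Gamma$. We use its item (i) with the weight $\min\{1,r/R\}$. Since $f_0^n\to f_0$ in $L^1$, this shows that the mass of the particles whose speed ever exceeds $R$ tends to $0$ as $R\to\infty$, uniformly in $n$. Moreover $|X(t)|\le|x|+|t|\sup_s|V(s)|$. Hence the measures $f^n(t)$ are tight, uniformly in $n$ and locally uniformly in $t$.

The fields $E^n(t)$ are bounded in $L^1_{\rm loc}$ in terms of the mass, and the $f^n$ are uniformly bounded. So $t\mapsto\iint\varphi f^n(t)$ is Lipschitz uniformly in $n$, for each $\varphi\in C_c^\infty$. By a diagonal argument and tightness, a subsequence of $f^n(t)$ converges for every $t$, both narrowly and weak$^*$ in $L^\infty$. The limit $f(t)$ is narrowly continuous in $t$ and has the same mass as $f_0$.

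In particular $\rho^n(t)\to\rho(t)=\int f(t)\,dv$ narrowly: no mass is left at infinite velocity. The kernel $K$ is the sum of a bounded continuous function and a function of arbitrarily small $L^1$ norm. Therefore $E^n(t)\to E(t)=K*\rho(t)$ strongly in $L^1_{\rm loc}$ for every $t$. This lets us pass to the limit in Equation \eqref{VP}. Item (iii) follows from Theorem \ref{thm:tight} for bounded weights, and then for all weights by truncation and monotone convergence.

A single radius $R$ satisfies the assumption of Theorem \ref{thm:tight}, (iii), for all large $n$. The products $|E^n|f^n$ converge to $|E|f$ in distributions, so
\[
\int_\R\iint\frac{|E|f}{R+|v|}\,dx\,dv\,dt<\infty .
\]
This implies \eqref{acf} for every $T$. The quoted result, applied in both time directions, gives (ii).

Finally, $\|f(t)\|_{L^2}=\|f_0\|_{L^2}=\lim_n\|f^n(t)\|_{L^2}$. Weak convergence and weak continuity are thereby upgraded to strong convergence and strong continuity in $L^2$. By tightness they hold in $L^1$ as well.
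\end{proof}

\begin{remark}
In the terminology of \cite{ACF}, the theorem says that $\rho^{\rm eff}=\rho$ for each limit of this kind. In the terminology of \cite{CGL}, the limiting measure is not deficient, and the masses converge at every time. The absence of return from infinity is here a conclusion, and no dynamical hypothesis is needed.
\end{remark}

\subsection{Scattering}

The space $\mathscr X$, unlike the energy space, is invariant under the pseudo--conformal transform, which sends $t=\infty$ to a finite time. Scattering is therefore one more instance of the absence of deficiency.

\begin{thm}[Scattering]\label{thm:scatter}
Let $f$ be any solution given by Theorem \ref{thm:exist}. There are $f_\pm\in\mathscr X$, with the same $L^p$ norms as $f_0$, such that
\[
\lim_{t\to\pm\infty}\iint\big|f(t,x+tv,v)-f_\pm(x,v)\big|\,dx\,dv=0 .
\]
Conversely, every element of $\mathscr X$ is the profile $f_+$ of such a solution.
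\end{thm}

\begin{proof}
By time reversal we need only treat $t\to+\infty$. Let $g^n$ be the global classical solution with datum $f_0^n(y,u+y)$. By uniqueness it agrees with $\mathcal P_1f^n$ on $[0,1)$. Theorem \ref{thm:exist} applies to these data. Along a further subsequence, $g^n$ converges to some $g\in C(\R;L^1)$ whose $L^p$ norms are those of $f_0$. With $s=t/(1+t)$, the definition of $\mathcal P_1$ gives in the limit
\begin{equation}\label{conf}
f(t,x+tv,v)=g\big(s,\ (1-s)x+sv,\ v-x\big),\qquad t\ge0 .
\end{equation}
As $s\to1$ we have $g(s)\to g(1)$ in $L^1$, and the linear maps on the right, which have determinant $1$, converge. So the left side converges in $L^1$ to $f_+(x,v):=g(1,v,v-x)$.

Conversely, given $f_+\in\mathscr X$, define $g(1)$ by this last formula. We apply Theorem \ref{thm:exist} from the initial time $s=1$, and obtain classical solutions $g^n$ with limit $g$. The data $f_0^n(x,v)=g^n(0,x,v-x)$ converge in $L^1$ to $f_0(x,v)=g(0,x,v-x)$, and they are bounded by $\|f_+\|_{L^\infty}=\|f_0\|_{L^\infty}$. Any limit $f$ of the corresponding classical solutions satisfies \eqref{conf}, and hence has the profile $f_+$.
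\end{proof}

\begin{remark}
If $\iint|x|^pf_0<\infty$ for some $0<p\le3$, the density decays at the rate of free transport. Indeed, for every $r>0$,
\[
\rho(t,x)\le C\|f_0\|_{L^\infty}\,(r/|t|)^4+r^{-p}\int|x-tv|^pf\,dv .
\]
Optimizing in $r$ and using Theorem \ref{thm:exist}, (iii), we find $\|\rho(t)\|_{L^{1+p/4}}=O\big(|t|^{-4p/(4+p)}\big)$.
\end{remark}

\begin{remark}\label{rem:sharp}
The sign of the interaction cannot be reversed. The attractive system in four dimensions has nonzero bounded steady states $F$ of compact support \cite{LMR}. By pseudo--conformal invariance,
\[
f(t,x,v)=F\Big(\frac{x}{1-t},\ (1-t)v+x\Big)
\]
is also a solution. As $t\to1$ all of its mass leaves every compact set of velocities, while its spatial density converges to a Dirac mass. Thus the attractive measure becomes totally deficient. We do not know whether Theorem \ref{thm:tight} holds for attractive forces at all masses below that of the ground state, nor whether repulsive forces can produce deficiency when $d\ge5$.
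\end{remark}

\end{document}
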